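\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\avv}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Lip}{Lip}
\allowdisplaybreaks

\title[Extensive bounds for Kuramoto--Sivashinsky]{Extensive bounds for the Kuramoto--Sivashinsky equation and a uniform amplitude bound for vanishing hyperviscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the $1$-d Kuramoto--Sivashinsky equation with period $L$ and zero mean. A long-standing conjecture says that the space-time averages of the squares of the solution and of its derivatives are bounded independently of $L$. Otto proved this up to a logarithm for derivatives of order in $(\frac13,2]$, and bounded the mean energy by $L^{2/3+}$ [J. Funct. Anal. (2009), vol. 257]. We prove the conjecture, for all derivatives and all moments, and deduce that the global attractor has dimension of order $L$. At individual large times, we bound the amplitude and the energy density by $C\log L$. The proof adapts two devices of Cheng, Faile \& Krupa [preprint (2026)]: a relative entropy whose weight creates coercivity, and the summation of short time errors along a stable semigroup. A second application is an $L^\infty$ bound for the hyperviscous Burgers equation that is uniform in the viscosity. The main step is a local Harnack inequality for the fourth-order equation solved by the potential.
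\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We study the $1$-d equation
\begin{equation}\label{ks}
\left\{\begin{aligned}
u_t+uu_x+\nu u_{xx}+u_{xxxx}&=0 & (t,x)&\in\R^+\times\R,\\
u(0,x)&=u^0(x) & x&\in\R,
\end{aligned}\right.
\end{equation}
where $0\le\nu\le1$ and $u^0\in L^\infty(\R)$. For $\nu=1$ this is the Kuramoto--Sivashinsky equation \cite{KT}, \cite{Siv}, and for $\nu=0$ it is the Burgers equation with hyperviscosity. The intermediate values arise from rescaling. By a \emph{solution} on a time interval we mean a smooth solution which is bounded on $I\times\R$ for each compact subinterval $I$. Duhamel's formula associates a unique such solution with $u^0$ on a maximal interval $(0,T^*)$ (see Lemma \ref{lem:local}). Every solution has a potential $h$, unique up to a constant, such that
\begin{equation}\label{height}
h_x=u,\qquad h_t+\tfrac12h_x^2+\nu h_{xx}+h_{xxxx}=0.
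\end{equation}
We call $h$ the \emph{height}. If $u$ is $L$-periodic with zero mean, then $h$ is $L$-periodic. For periodic functions we write
\[
\av{g}:=\frac1L\int_0^Lg\,dx,\qquad \avv{g}:=\limsup_{T\to\infty}\frac1T\int_1^T\av{g(t,\cdot)}\,dt .
\]

\subsection{The extensivity problem}
Most of our results concern the following setting.
\begin{quotation}
\textbf{(KS)} $\nu=1$, $L\ge2\pi$, and $u^0$ is $L$-periodic with zero mean.
\end{quotation}
Under \textbf{(KS)}, solutions are global, each derivative is bounded on $[1,\infty)\times\R$, and the flow on mean-zero periodic $L^2$ functions has a compact global attractor $\mathcal A_L$ \cite{NST}, \cite{Il}, \cite{CEES}, \cite{Good}. For large $L$ the dynamics is chaotic. Simulations show that its local statistics do not depend on $L$, and that the number of positive Lyapunov exponents is proportional to $L$ \cite{Man}, \cite{WH}. This behavior is called \emph{extensive}. It leads to a well-known problem, discussed for instance in \cite{Otto}, \cite{GJO}, \cite{GF}.

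\medskip\noindent
\underline{\textbf{Question 1:}} Under \textbf{(KS)}, are the mean energy $\avv{u^2}$ and the averages $\avv{(|\partial_x|^\alpha u)^2}$, $\alpha>0$, bounded independently of $L$ and $u^0$? Is the dimension of $\mathcal A_L$ of order $L$?
\medskip

Nicolaenko, Scheurer \& Temam \cite{NST} proved $\limsup_{t\to\infty}\av{u^2}\le CL^4$ for odd solutions. Their background flow method was refined to give $CL^{11/5}$ by Collet, Eckmann, Epstein \& Stubbe \cite{CEES}, and $CL^2$ by Bronski \& Gambill \cite{BG}. Giacomelli \& Otto \cite{GO} reached $o(L^2)$ by comparing $u$ at large scales with entropy solutions of the Burgers equation. Otto \cite{Otto} then proved
\begin{equation}\label{otto}
\avv{u^2}\le C_\delta L^{2/3+\delta}\quad(\delta>0),\qquad
\avv{(|\partial_x|^\alpha u)^2}\le C_\alpha(\log L)^{10/3}\quad(\tfrac13<\alpha\le2).
\end{equation}
Goldman, Josien \& Otto \cite{GJO} simplified the argument and lowered the power of the logarithm. To our knowledge these are the best bounds for general solutions. Bounds independent of $L$ are known for steady states \cite{Mich}, and the semidefinite programs of Goluskin \& Fantuzzi \cite{GF} give numerical evidence for a uniform bound on $\avv{u^2}$.

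\subsection{Main results}
We answer both parts of Question 1 affirmatively.

\begin{theorem}\label{thm:main}
There are universal constants $C$ and $c_j>0$, $j=0,1,2,\dots$, such that under \textbf{(KS)}
\[
\avv{\exp\big(c_j|\partial_x^ju|^{3/(3+j)}\big)}\le C .
\]
In particular, $\avv{(|\partial_x|^\alpha u)^2}\le C_\alpha$ for every $\alpha\ge0$, with $C_\alpha$ independent of $L$ and $u^0$.
\end{theorem}

\begin{corollary}\label{cor:dim}
For $L\ge2\pi$, the Hausdorff and fractal dimensions of the attractor satisfy
\[
L/\pi-2\le\dim_H\mathcal A_L\le\dim_F\mathcal A_L\le CL .
\]
\end{corollary}

Without the time average, we lose a logarithm.

\begin{theorem}\label{thm:sup}
Let $\nu=1$. For every $u^0\in L^\infty(\R)$ the solution is global, and
\begin{equation}\label{supline}
\norm{u(t)}_{L^\infty}\le C\big(\norm{u^0}_{L^\infty}+\log(2+t)\big),\qquad t>0 .
\end{equation}
If \textbf{(KS)} holds, then, whatever the size of $u^0$,
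\begin{equation}\label{supper}
\norm{u(t)}_{L^\infty}\le C\log L\quad\text{and}\quad\av{u(t)^2}\le C\log L,\qquad t\ge5L .
\end{equation}
\end{theorem}

We add three comments.
\begin{itemize}
\item Theorem \ref{thm:main} removes both the power of $L$ and the logarithm from \eqref{otto}, as well as the restriction on $\alpha$.
\item The lower bound in Corollary \ref{cor:dim} is classical. The upper bound is new.
\item A stronger form of the extensivity conjecture asks for \eqref{supper} without the logarithms. We do not prove that form. The previous bound at individual times was $\av{u^2}=o(L^2)$.
\end{itemize}

\subsection{On vanishing hyperviscosity}
The same method applies to
\begin{equation}\label{hyper}
u^\varepsilon_t+u^\varepsilon u^\varepsilon_x+\varepsilon u^\varepsilon_{xxxx}=0,\qquad u^\varepsilon(0,\cdot)=u^0 .
\end{equation}
This equation has no maximum principle. Tadmor \cite{Tad} proved that hyperviscous approximations of convex conservation laws converge to the entropy solution, under the hypothesis that they are uniformly bounded. We verify this hypothesis for \eqref{hyper} and obtain an error estimate that is uniform in time. Denote the Hopf--Lax semigroup on Lipschitz functions by
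\[
S_\tau f(x):=\min_{y\in\R}\Big[f(y)+\frac{(x-y)^2}{2\tau}\Big]\quad(\tau>0),\qquad S_0f:=f .
\]

\begin{theorem}\label{thm:hyper}
Let $u^0\in L^\infty(\R)$ have the primitive $h^0$, and let $\varepsilon>0$. Then \eqref{hyper} has a global solution. If $h^\varepsilon$ is its potential, with $h^\varepsilon_t+\frac12(h^\varepsilon_x)^2+\varepsilon h^\varepsilon_{xxxx}=0$ and $h^\varepsilon(0,\cdot)=h^0$, then for all $t>0$
\[
\norm{u^\varepsilon(t)}_{L^\infty}\le C\norm{u^0}_{L^\infty},\qquad
\norm{h^\varepsilon(t)-S_th^0}_{L^\infty}\le C\varepsilon^{1/3}\norm{u^0}_{L^\infty}^{2/3}.
\]
\end{theorem}

\subsection{Weighted relative entropy and comparison with the inviscid semigroup}
Our approach comes from the work of Cheng, Faile \& Krupa \cite{CFK} on uniqueness for $2\times2$ conservation laws. It uses two of their ideas.

The first is in \cite[Section 4.2]{CFK}. There, the relative entropy of Dafermos \cite{Daf} and DiPerna \cite{DiP} is multiplied by a monotone function of a wave coordinate, in the spirit of the $a$-contraction theory of Kang \& Vasseur \cite{KV}. The derivatives of the weight, paired with the entropy and its flux, form a coercive term. That term absorbs the errors which have no sign.

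The second is in \cite[Section 2]{CFK}. The $L^2$ estimate, which asks very little of the rough solution, is used only for short times and together with a mollification. Each short time error is then carried to the final time by a stable semigroup, and the errors are added.

Here the weight is a decreasing function of the height, and the semigroup is $S_\tau$. The outcome is the following estimate, from which all the results above follow. Its constants do not depend on the solution in any way.

\begin{theorem}\label{thm:tool}
Let $0\le\nu\le1$, and let $h$ be the height of a solution on $(0,T^*)$.
\begin{enumerate}
\item[(a)] For $0<s\le t<T^*$ and $\tau>0$,
\[
\norm{S_\tau h(t)-S_{\tau+t-s}h(s)}_{L^\infty}\le C\big(\nu^3(t-s)+s^{-1/2}+\tau^{-1/2}\big).
\]
\item[(b)] Let $t<T^*$, $0<\tau\le\min(t/3,\nu^{-2})$, and $w:=S_\tau h(t-\tau)$. Then for all $x\in\R$ and $j\ge0$,
\[
|\partial_x^ju(t,x)|\le C_j\big(\tau^{-1/2}+w(x)-S_\tau w(x)\big)^{(3+j)/2}.
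\]
\end{enumerate}
\end{theorem}

Several other ideas have earlier sources. The view of \eqref{ks} as a perturbed Burgers equation is that of \cite{GO}, \cite{Otto}, \cite{GJO}. The coercive term created by our weight is the quartic expression familiar from compensated compactness. De Lellis, Otto \& Westdickenberg \cite{DOW} produced it by testing one entropy inequality against a function of the potential, in their proof of Panov's theorem \cite{Pan} that a single entropy selects the right solution. Lemma \ref{lem:entropy} can be read as a quantitative version of their argument which tolerates the fourth-order term. The choice of a worst point in Lemma \ref{lem:gradient} is a standard device (see e.g. \cite{PQS}). Finally, for Hamilton--Jacobi equations with bounded forcing, logarithmic velocity bounds appear in \cite{KKS} and higher integrability of the gradient in \cite{CPT}.

\subsection{Open problems}
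Two questions are left open.

\medskip\noindent
\textbf{Open Problem \#1:} Are the logarithms in Theorem \ref{thm:sup} necessary? Bounded forcing can accelerate Lagrangian minimizers logarithmically \cite{KKS}. We therefore do not expect Theorem \ref{thm:tool} alone to remove them.

\medskip\noindent
\textbf{Open Problem \#2:} Does the amplitude bound of Theorem \ref{thm:hyper} hold for general convex fluxes and for hyperviscosity of any order?

\subsection{Outline of the paper}
Section \ref{sec:main} derives the main results from Theorem \ref{thm:tool}. In Section \ref{sec:structure} we state a local Harnack inequality, Proposition \ref{prop:harnack}, and show that it implies Theorem \ref{thm:tool}. Section \ref{sec:entropy} contains the weighted relative entropy estimate, and Section \ref{sec:harnack} uses it to prove Proposition \ref{prop:harnack}. Two standard parabolic lemmas are in Appendix \ref{app}.

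\subsection{Notation}
\begin{itemize}
\item The letters $C$ and $c$ stand for positive universal constants, whose values may change. A subscript $j$ allows dependence on the order of differentiation. These constants never depend on $L$, on $\nu$, or on the solution.
\item We write $Q_r(t,x):=[t-r^4,t]\times[x-r,x+r]$ and $Q_r:=Q_r(0,0)$. We set $\nu^{-2}=\infty$ when $\nu=0$.
\end{itemize}

\section{The main ideas and proofs of Theorem \ref{thm:main}, Corollary \ref{cor:dim}, Theorem \ref{thm:sup}, and Theorem \ref{thm:hyper}}\label{sec:main}
Throughout this section we take Theorem \ref{thm:tool} as given.

\subsection{The Hopf--Lax semigroup and the mean energy}
We use the following classical properties, for Lipschitz $f$ (see \cite[Sections 3.3--3.4]{Evans}).
\begin{enumerate}
\item[(S1)] $S_\tau$ is an order-preserving semigroup which commutes with adding constants, so it is a contraction in $L^\infty$. Also $\Lip S_\tau f\le\Lip f$ and $0\le f-S_\tau f\le\frac\tau2(\Lip f)^2$.
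\item[(S2)] The function $S_\tau f(x)-x^2/(2\tau)$ is concave. If $f$ is $L$-periodic, then $\Lip S_\tau f\le L/\tau$, and $S_\tau f\to\min f$ uniformly as $\tau\to\infty$.
\item[(S3)] The function $g(\tau,x)=S_\tau f(x)$ is Lipschitz and solves $g_\tau+\frac12g_x^2=0$ a.e., and $g_x$ is the entropy solution of the Burgers equation. For periodic $f$, $\av{g_x^2}$ is thus nonincreasing in $\tau$, so that $\tau\mapsto\av{S_\tau f}$ is convex.
\end{enumerate}

The bound on the mean energy is now immediate. Assume \textbf{(KS)}. Averaging \eqref{height}, and testing \eqref{ks} with $u$, we find
\begin{equation}\label{identities}
\frac{d}{dt}\av h=-\frac12\av{u^2},\qquad
\frac12\frac{d}{dt}\av{u^2}=\av{u_x^2}-\av{u_{xx}^2}\le\av{u^2}-\av{u_x^2},
\end{equation}
where we used $2\av{u_x^2}\le\av{u^2}+\av{u_{xx}^2}$. So the energy measures how fast the height descends. Letting $\tau\to\infty$ in Theorem \ref{thm:tool}(a) gives $\min h(T)\ge\min h(1)-CT$ for $T\ge1$. Hence
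\begin{equation}\label{meanenergy}
\frac12\int_1^T\av{u^2}\,dt\le\av{h(1)}-\min h(T)\le L\av{u(1)^2}^{1/2}+CT,
\end{equation}
and $\avv{u^2}\le C$.

\subsection{Two consequences of Theorem \ref{thm:tool}}
When $\nu=1$, set
\[
W(t):=S_1h(t-1).
\]
By Theorem \ref{thm:tool}(a), there is a universal $A\ge1$ such that
\begin{equation}\label{step}
\norm{W(t+1)-S_1W(t)}_{L^\infty}\le A,\qquad t\ge2 .
\end{equation}
The slopes of $W$ control all derivatives of $u$.

\begin{lemma}\label{lem:transfer}
Let $\nu=1$, $t\ge3$, $B\ge0$, $p\ge1$ and $x\in\R$. If $W(t,x)-W(t,y)\le B+p|x-y|$ for all $y\in\R$, then $|\partial_x^ju(t,x)|\le C_j(B+p^{2/3})^{(3+j)/2}$.
\end{lemma}
\begin{proof}
Let $\tau=p^{-4/3}\le1$ and $w=S_\tau h(t-\tau)$. Theorem \ref{thm:tool}(a), between the times $t-1$ and $t-\tau$, gives $\norm{w-W(t)}_{L^\infty}\le Cp^{2/3}$. The hypothesis gives $W(t,x)-S_\tau W(t)(x)\le B+p^2\tau/2$. Therefore $w(x)-S_\tau w(x)\le B+Cp^{2/3}$, and Theorem \ref{thm:tool}(b) applies.
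\end{proof}

\begin{lemma}\label{lem:direct}
If $0<s\le t$ and $|u|\le M$ at the times $s$ and $t$, where $M>0$, then
\[
\norm{h(t)-S_{t-s}h(s)}_{L^\infty}\le C\big(\nu^3(t-s)+s^{-1/2}+M^{2/3}\big).
\]
\end{lemma}
\begin{proof}
Both functions are $M$-Lipschitz, so applying $S_\tau$ changes each by at most $\tau M^2/2$. Use Theorem \ref{thm:tool}(a) with $\tau=M^{-4/3}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We show that large slopes of $W$ are exponentially rare, by a version of F. Riesz's rising sun argument. For $p>0$ and a periodic Lipschitz function $f$, put
\[
R_pf(x):=\min_{y\le x}\,[f(y)+p(x-y)],\qquad d_pf:=f-R_pf\ge0 .
\]
These functions are periodic and Lipschitz. The function $d_pf$ is nonincreasing in $p$, and it vanishes wherever $f$ is minimal. Since $R_pf(x)-px$ is the running minimum of $f(x)-px$, we have $\partial_xR_pf=p$ on the open set $\{d_pf>0\}$. Also $\norm{d_pf-d_pg}_{L^\infty}\le2\norm{f-g}_{L^\infty}$.

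\begin{lemma}\label{lem:sun}
Let $f$ be periodic and Lipschitz, with $f(x)-x^2/2$ concave. Let $p,B>0$ and $p'=p+2B$. Then
\[
\av{(d_pS_1f-B)_+}\le\av{(d_pf-B)_+}-\tfrac12B^2\av{\one_{\{d_{p'}S_1f>1\}}}.
\]
\end{lemma}
\begin{proof}
\textbf{Step 1: a fixed time.} We claim that
\begin{equation}\label{static}
\av{|\partial_x(d_pf-B)_+|^2}\ge B^2\av{\one_{\{d_{p'}f>1\}}}.
\end{equation}
Let $(a,b)$ be a component of $\{d_{p'}f>0\}$ on which $d_{p'}f$ exceeds $1$ somewhere. Set $g(x)=f(x)-f(a)-p'(x-a)$. Then $g=d_{p'}f$ on $[a,b]$, and $g\ge0$ to the left of $a$ because $d_{p'}f(a)=0$. So $a$ is a local minimum of $g$. Concavity of $g-x^2/2$ then forces $g(x)\le(x-a)^2/2$, and hence $b-a\ge1$.

On $(a,b)$ we have $d_pf>0$, so $\partial_xd_pf=f_x-p$. As $g(b)=0$, it follows that $d_pf(b)-d_pf(a)=2B(b-a)$. Thus $(d_pf-B)_+$ increases from $a$ to $b$ by at least $2B(b-a)-B\ge B(b-a)$. By the Cauchy--Schwarz inequality,
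\[
\int_a^b|\partial_x(d_pf-B)_+|^2\,dx\ge B^2(b-a).
\]
Summing over the components in one period gives \eqref{static}.

\textbf{Step 2: evolution.} The operators $R_p$ and $S_s$ are inf-convolutions, so they commute. Thus $d(s,\cdot):=d_pS_sf=S_sf-S_sR_pf$. By (S3),
\begin{equation}\label{deq}
\partial_sd+p\,\partial_xd=-\tfrac12(\partial_xd)^2\qquad\text{a.e.}
\end{equation}
Indeed, $\partial_xS_sR_pf=p$ on $\{d>0\}$, and both derivatives of $d$ vanish a.e. on $\{d=0\}$. From \eqref{deq},
\[
\av{(d_pf-B)_+}-\av{(d_pS_1f-B)_+}=\frac12\int_0^1\av{|\partial_x(d_pS_sf-B)_+|^2}\,ds .
\]
Each $S_sf$ is an infimum of translates of $f$ plus constants, so $S_sf-x^2/2$ is concave and \eqref{static} applies to it. Finally, \eqref{deq} with $p'$ in place of $p$ shows that $s\mapsto d_{p'}S_sf(x+p's)$ is nonincreasing. So $\av{\one_{\{d_{p'}S_sf>1\}}}$ is smallest at $s=1$, and the lemma follows.
\end{proof}

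Assume \textbf{(KS)} and fix $B=1+2A$, so that $B^2\ge8A$. For $t\ge2$ define
\[
e(t,p):=\av{(d_pW(t)-B)_+},\qquad \Pi(t,p):=\av{\one_{\{d_pW(t)>B\}}}.
\]
By \eqref{step}, $d_pW(t+1)$ and $d_pS_1W(t)$ differ by at most $2A$, for every $p$. Therefore
\[
e(t+1,p)\le\av{(d_pS_1W(t)-B)_+}+2A\,\Pi(t+1,p),\qquad
\Pi(t+1,p')\le\av{\one_{\{d_{p'}S_1W(t)>1\}}}.
\]
By (S2), Lemma \ref{lem:sun} applies to $f=W(t)$. It yields
\[
e(t+1,p)\le e(t,p)+2A\,\Pi(t+1,p)-4A\,\Pi(t+1,p+2B).
\]
Integrate over $2\le t\le T$, use $e\ge0$, divide by $T$ and let $T\to\infty$. We obtain
\[
\avv{\one_{\{d_{p+2B}W>B\}}}\le\tfrac12\avv{\one_{\{d_pW>B\}}},\qquad\text{and so}\qquad\avv{\one_{\{d_pW>B\}}}\le Ce^{-cp},
\]
where bounded time intervals play no role in the averages.

The inequality $d_pW(t)(x)\le B$ is the hypothesis of Lemma \ref{lem:transfer} for $y\le x$. The points $y\ge x$ are handled by applying the same argument to the height $h(t,-x)$. Writing $X=|\partial_x^ju|^{3/(3+j)}$, we conclude that
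\[
\avv{\one_{\{X>C_jp\}}}\le Ce^{-cp},\qquad p\ge1 .
\]
With these same constants,
\[
e^{cX/(2C_j)}\le e^{c/2}+\sum_{p=1}^\infty e^{c(p+1)/2}\one_{\{X>C_jp\}}.
\]
For a given solution $X$ is bounded on $t\ge1$, so the sum has finitely many nonzero terms. We may therefore apply $\avv{\cdot}$ term by term, which proves the first assertion. The second follows from Parseval's identity and $|k|^{2\alpha}\le1+|k|^{2j}$ for $j\ge\alpha$. \qed

\subsection{Proof of Corollary \ref{cor:dim}}
The attractor contains the unstable manifold of $0$. Its dimension is the number of $k\in\frac{2\pi}L\mathbb Z$ with $0<|k|<1$, which is at least $L/\pi-2$.

For the upper bound we use the trace criterion of Constantin, Foias \& Temam; see \cite[Chapter V]{Temam}, and \cite[Chapter VI]{Temam} for its application to this equation. Let $\mathcal L(t)\phi=-\phi_{xxxx}-\phi_{xx}-(u(t)\phi)_x$ and
\[
q_n:=\limsup_{T\to\infty}\sup_{u^0\in\mathcal A_L}\frac1T\int_0^T\sup\sum_{i=1}^n(\mathcal L(t)\phi_i,\phi_i)_{L^2}\,dt ,
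\]
where the inner supremum is over $L^2(0,L)$-orthonormal families of smooth periodic mean-zero functions. The criterion states that if $q_n<0$, then
\[
\dim_F\mathcal A_L\le n\Big(1+\max_{i<n}\frac{(q_i)_+}{|q_n|}\Big).
\]

Set $\varrho=\sum_i\phi_i^2$. We recall Rumin's proof \cite{Rum} of the Lieb--Thirring inequality that we need. Let $\phi_i^\kappa$ be the part of $\phi_i$ with frequencies $|k|>\kappa$. Bessel's inequality gives $\sum_i|\phi_i-\phi_i^\kappa|^2\le\kappa/\pi$ pointwise. Hence
\[
\sum_i\norm{\phi_i''}_{L^2}^2=\int_0^L\!\!\int_0^\infty4\kappa^3\sum_i|\phi_i^\kappa|^2\,d\kappa\,dx
\ge\int_0^L\!\!\int_0^\infty4\kappa^3\big(\sqrt\varrho-\sqrt{\kappa/\pi}\big)_+^2\,d\kappa\,dx=c\int_0^L\varrho^5\,dx .
\]
Using $2\norm{\phi_i'}_{L^2}^2\le1+\norm{\phi_i''}_{L^2}^2$, Young's inequality, and $\int_0^L\varrho^5\ge n^5/L^4$, we get
\[
\sum_i(\mathcal L\phi_i,\phi_i)_{L^2}\le-\frac12\sum_i\norm{\phi_i''}_{L^2}^2+\frac12\int_0^L(1+|u_x|)\varrho\,dx\le-c\,\frac{n^5}{L^4}+CL\big(1+\av{u_x^2}\big).
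\]
The set $\mathcal A_L$ is invariant and bounded in $L^2$. So \eqref{identities} and \eqref{meanenergy} give $\int_0^T\av{u_x^2}\,dt\le CT+C(L)$ for all $u^0\in\mathcal A_L$. Thus $q_n\le CL-cn^5/L^4$ for every $n$. Taking the least $n$ with $cn^5/L^4\ge2CL$, we find $\dim_F\mathcal A_L\le2n$, which is at most a universal multiple of $L$. \qed

\subsection{Proof of Theorem \ref{thm:sup}}\label{sec:sup}
\noindent\textbf{Step 1: the range $\nu t\le3$.} For later use we allow $\nu\in\{0,1\}$ in this step. Let $M=\max(\norm{u^0}_{L^\infty},\nu)$, which we may assume is positive. By Lemma \ref{lem:local}, $|u|\le CM$ up to the time $3t_0$, where $t_0=cM^{-4/3}\le\nu^{-2}$. Let $3t_0\le t<T^*$ with $\nu t\le3$, and put
\[
w=S_{t_0}h(t-t_0),\qquad g=S_{t-t_0}h(t_0).
\]
Then $\Lip g\le CM$, and Theorem \ref{thm:tool}(a) gives $\norm{w-g}_{L^\infty}\le CM^{2/3}$. By (S1),
\[
w-S_{t_0}w\le2\norm{w-g}_{L^\infty}+\tfrac12t_0(\Lip g)^2\le CM^{2/3}.
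\]
So Theorem \ref{thm:tool}(b) gives $\norm{u(t)}_{L^\infty}\le CM$.

\medskip\noindent\textbf{Step 2: summation over dyadic times.} Let $\nu=1$ and $3\le t<T^*$. Set $\tau_n=\min(2^n,t-1)$ and $w_n=S_{\tau_n}h(t-\tau_n)$, so that $w_0=W(t)$. By Theorem \ref{thm:tool}(a), $\norm{w_n-w_{n+1}}_{L^\infty}\le C\tau_n$. At a point $x$ where $w_n$ is differentiable, (S2) gives $w_n(x\pm\tau_n)\le w_n(x)\pm\tau_nw_n'(x)+\tau_n/2$. Hence
\[
\Lip w_n\le\frac12+\frac1{\tau_n}\sup_x|w_n(x+\tau_n)-w_n(x)|\le\Lip w_{n+1}+C,
\]
and $\Lip W(t)\le\Lip w_n+Cn$ for all $n$.

For the first $n$ with $\tau_n=t-1$, Step 1 gives $\Lip w_n\le\norm{u(1)}_{L^\infty}\le CM$. Lemma \ref{lem:transfer} with $B=0$ now gives \eqref{supline} on $(0,T^*)$. In particular $T^*=\infty$.

If \textbf{(KS)} holds and $t\ge3L$, choose instead $n$ with $L\le2^n<2L$. Then $\Lip w_n\le1$ by (S2). Lemma \ref{lem:transfer} gives $\norm{u(t)}_{L^\infty}\le M_L:=C\log L$.

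\medskip\noindent\textbf{Step 3: the energy at a fixed time.} Assume \textbf{(KS)} and $t\ge5L$. For $1\le\tau\le2L$ let
\[
\mathcal E(\tau):=\frac{\av{h(t-\tau)}-\av{h(t)}}\tau=\frac1{2\tau}\int_{t-\tau}^t\av{u^2}\,ds .
\]
Let $1\le\tau\le L$ and $F(\sigma)=\av{S_\sigma h(t-2\tau)}$. By Lemma \ref{lem:direct}, $F(\tau)$ and $F(2\tau)$ are within $C(\tau+M_L^{2/3})$ of $\av{h(t-\tau)}$ and $\av{h(t)}$ respectively. By (S3), $2F(\tau)\le F(0)+F(2\tau)$. Together these give
\[
\mathcal E(\tau)\le\mathcal E(2\tau)+C\big(1+M_L^{2/3}/\tau\big).
\]
For $\tau=2^n\in[L,2L)$ we have $S_\tau h(t-\tau)\ge\min h(t-\tau)\ge\av{h(t-\tau)}-LM_L$. So Lemma \ref{lem:direct} gives $\mathcal E(2^n)\le CM_L$. Summing over dyadic $\tau$, we find $\mathcal E(1)\le C\log L$. Finally, \eqref{identities} and Gronwall's inequality give $\av{u(t)^2}\le2e^2\mathcal E(1)$. \qed

\subsection{Proof of Theorem \ref{thm:hyper}}
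The substitution $u^\varepsilon(t,x)=u(t/\delta,x/\delta)$, $h^\varepsilon(t,x)=\delta h(t/\delta,x/\delta)$ with $\delta=\varepsilon^{1/3}$ reduces the theorem to $\varepsilon=1$. This is \eqref{ks} with $\nu=0$. Let $M=\norm{u^0}_{L^\infty}>0$. Step 1 of Section \ref{sec:sup} now covers all times, so the solution is global and $|u|\le CM$.

The kernel of $e^{-t\partial_x^4}$ has integral one, bounded $L^1$ norm, and first absolute moment $Ct^{1/4}$. Duhamel's formula for $h$ therefore gives $\norm{h(t)-h^0}_{L^\infty}\le C(Mt^{1/4}+M^2t)$. With (S1), this proves $\norm{h(t)-S_th^0}_{L^\infty}\le CM^{2/3}$ for $t\le t_0$. For $t>t_0$, apply Lemma \ref{lem:direct} with $s=t_0$ and use that $S_{t-t_0}$ is a contraction. \qed

\section{Structure of the equation and the main proposition}\label{sec:structure}
From now on $0\le\nu\le1$. A \emph{height} on a closed rectangle is any smooth solution of the second equation in \eqref{height} on it, with no boundary conditions, and $u=h_x$. Apart from translations and the addition of constants, we use two symmetries:
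\begin{equation}\label{sym}
h\mapsto h(t,x+pt)-px-\tfrac12p^2t,\qquad h\mapsto\ell^2h(\ell^4t,\ell x).
\end{equation}
The first is the Galilean transformation, and it preserves $\nu$. We call the second \emph{rescaling by $\ell$}. It replaces $\nu$ by $\nu\ell^2$, multiplies $\partial_x^ju$ by $\ell^{3+j}$, and turns $S_{\ell^4\tau}$ into $S_\tau$.

The main proposition says that a lower bound on the height, nearly attained at one point, controls the solution completely.

\begin{proposition}\label{prop:harnack}
There is a universal $C_*\ge1$ with the following property. Let $K\ge1$, and let $h\ge0$ be a height on $[-1/K,0]\times[-3,3]$ with $\min_{|x|\le1}h(0,x)\le K$. Then for $|x|\le1$ and $j\ge0$,
\[
h(0,x)\le C_*K,\qquad|\partial_x^ju(0,x)|\le C_jK^{(3+j)/2}.
\]
\end{proposition}

In the rest of this section we deduce Theorem \ref{thm:tool}. At a minimizer in the Hopf--Lax formula, $h$ lies above a parabola at one instant. To apply Proposition \ref{prop:harnack}, we must extend this lower bound to earlier times. This is where mollification enters.

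We will use the identity
\begin{equation}\label{tilt}
S_\tau(f-p\,\cdot)(x)=S_\tau f(x+\tau p)-px-\tfrac12\tau p^2,
\end{equation}
in which the two minimization problems have the same minimizers. Suppose that $y$ is a minimizer for $S_\tau h(t)(x)$. Translate $(t,y)$ to the origin, apply the Galilean transformation with $p=(x-y)/\tau$, and subtract a constant. By \eqref{tilt}, this reduces to the case
\begin{equation}\label{normal}
t=0,\qquad x=y=0,\qquad S_\tau h(0)(0)=h(0,0)=0 .
\end{equation}

\subsection{The mollified height}
Let $\gamma(x)=c(1-x^2)_+^6$, with $c$ chosen so that $\int\gamma=1$. Set $\bar h=\gamma*h$ and $\bar u=\gamma*u$, the convolution being in $x$. With $v(y)=u(t,x-y)-\bar u(t,x)$, equation \eqref{height} gives
\[
\bar h_t+\tfrac12\bar h_x^2=-\int_{-1}^1\Big[\tfrac12\gamma v^2+(\nu\gamma'+\gamma''')v\Big]dy\le\int_{-1}^1\frac{(|\gamma'|+|\gamma'''|)^2}{2\gamma}\,dy=:C_\gamma<\infty .
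\]
So the derivative of $\bar h$ along any line of speed $p$ is at most $C_\gamma+p^2/2$. Consequently
\begin{equation}\label{subsol}
\bar h(t)\le S_{t-s}\bar h(s)+C_\gamma(t-s)\le\bar h(s)+C_\gamma(t-s),\qquad s\le t .
\end{equation}

\begin{lemma}\label{lem:gap}
If $h$ is the height of a solution on $[t-1,t]$, then $\norm{S_1\bar h(t)-S_1h(t)}_{L^\infty}\le C$.
\end{lemma}
\begin{proof}
Averaging $S_1h(x)\le h(y-z)+\frac12(x-y+z)^2$ against $\gamma(z)$, and minimizing in $y$, gives $S_1h\le S_1\bar h+\frac12$. For the other direction, let
\[
\Theta(s):=\sup_x\big[S_1\bar h(s)(x)-S_1h(s)(x)\big].
\]
This function is bounded on $[t-1,t]$, because $|\bar h-h|\le\norm u_{L^\infty}$. It is unchanged by Galilean transformations, by \eqref{tilt} and because $\gamma$ is even.

We claim that the following holds for a universal $\Theta_0$. If $\Theta(s)\ge\Theta_0$, $K:=\Theta(s)/(2C_*)$, and $s-1/K\ge t-1$, then
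\begin{equation}\label{growth}
\Theta(s')\ge\Big(1+\frac1{4C_*}\Big)\Theta(s)\qquad\text{for some }s'\in[s-1/K,s].
\end{equation}
Write $\Theta=\Theta(s)$. Pick $x$ at which the supremum is attained up to an error $1$, and normalize as in \eqref{normal} with $\tau=1$. Then
\[
\bar h(0,0)\ge S_1\bar h(0)(0)\ge\Theta-1 .
\]
Suppose that $h\ge-K$ on $[-1/K,0]\times[-3,3]$. Proposition \ref{prop:harnack}, applied to $h+K$, would give $\bar h(0,0)\le C_*K=\Theta/2$. This is impossible for large $\Theta$. So $h(s',y')<-K$ at some point of that rectangle, and $S_1h(s')(0)\le-K+\frac92$. On the other hand, \eqref{subsol} gives $S_1\bar h(s')(0)\ge\Theta-1-C_\gamma$. Hence
\[
\Theta(s')\ge\Theta+K-C_\gamma-6\ge\Theta+K/2
\]
if $\Theta_0$ is large. This proves \eqref{growth}.

If $\Theta(t)\ge\max\big(\Theta_0,2C_*(4C_*+1)\big)$, we can iterate \eqref{growth} indefinitely starting from $t$, since the time steps add up to at most $2C_*(4C_*+1)/\Theta(t)\le1$. This contradicts the boundedness of $\Theta$.
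\end{proof}

\begin{lemma}\label{lem:contact}
Let $h$ be the height of a solution on $[t-2,t]$, and let $x\in\R$. Then
\begin{align}
h(s,y)&\ge S_1h(t)(x)-C\qquad\text{for }t-1\le s\le t,\ |y-x|\le3,\label{below}\\
\min_{|y-x|\le1}h(t,y)&\le S_1h(t-1)(x)+C.\label{above}
\end{align}
Moreover, if $\tau\ge1$ and $y$ is a minimizer for $S_\tau h(t)(x)$, then $|\partial_x^ju(t,y)|\le C_j$ for all $j\ge1$.
\end{lemma}
\begin{proof}
Lemma \ref{lem:gap} holds at each time in $[t-1,t]$. Together with \eqref{subsol}, it gives
\[
h(s,y)+\tfrac92\ge S_1h(s)(x)\ge S_1\bar h(s)(x)-C\ge S_1\bar h(t)(x)-C\ge S_1h(t)(x)-C
\]
and
\[
\min_{|y-x|\le1}h(t,y)\le\bar h(t,x)\le S_1\bar h(t-1)(x)+C_\gamma\le S_1h(t-1)(x)+C .
\]
For the last assertion, normalize as in \eqref{normal}. This does not change $\partial_x^ju$ at the point in question when $j\ge1$. Since $S_\tau h\le S_1h\le h$, we have $S_1h(0)(0)=0$. By \eqref{below}, $h\ge-C$ on $[-1,0]\times[-3,3]$. Now apply Proposition \ref{prop:harnack} to $h+C$.
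\end{proof}

\subsection{Proof of Theorem \ref{thm:tool}}
(a) Fix $x$ and set $T=t+\tau$. We restart the semigroup from the solution at each time $\sigma\in[s,t]$ and run it to the time $T$:
\[
m(\sigma):=S_{T-\sigma}h(\sigma)(x)=\min_y\Phi(\sigma,y),\qquad\Phi(\sigma,y):=h(\sigma,y)+\frac{(x-y)^2}{2(T-\sigma)} .
\]
Since $u$ is bounded on $[s,t]\times\R$, the minimizers stay in a bounded set, and $m$ is Lipschitz. Let $m$ be differentiable at $\sigma\in(s,t)$, and let $y$ be a minimizer there. Then $m\le\Phi(\cdot,y)$ with equality at $\sigma$, and $u(\sigma,y)=(x-y)/(T-\sigma)$. Hence
\[
m'(\sigma)=\partial_\sigma\Phi(\sigma,y)=\big(h_t+\tfrac12u^2\big)(\sigma,y)=-(\nu u_x+u_{xxx})(\sigma,y).
\]
Let $\ell^4=\min(T-\sigma,\sigma/3,\nu^{-2})$. After rescaling by $\ell$, Lemma \ref{lem:contact} applies. It gives $|u_x|\le C\ell^{-4}$ and $|u_{xxx}|\le C\ell^{-6}$ at $(\sigma,y)$. As $\nu\le\ell^{-2}$,
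\[
|m'(\sigma)|\le C\ell^{-6}\le C\big(\nu^3+\sigma^{-3/2}+(T-\sigma)^{-3/2}\big).
\]
Integrating from $s$ to $t$ proves (a).

(b) By rescaling we may take $\tau=1$ and $t\ge3$. By \eqref{below}, the height $g=h-S_1h(t)(x)+C$ is nonnegative on $[t-1,t]\times[x-3,x+3]$. Part (a) gives $S_1h(t)\ge S_1w-C$. So \eqref{above} yields
\[
\min_{|y-x|\le1}g(t,y)\le w(x)-S_1w(x)+C=:K,
\]
where we may take $K\ge1$. Proposition \ref{prop:harnack} gives (b). \qed

\section{The weighted relative entropy estimate}\label{sec:entropy}
For the Burgers equation, the relative entropy with respect to a constant state $p$ and its flux are
\[
\eta(u|p)=\tfrac12(u-p)^2,\qquad q(u;p)=\tfrac13(u-p)^3+p\,\eta(u|p).
\]
Let $H=h-px+\frac12p^2t$ be the height relative to that state. For a smooth inviscid solution and any function $\alpha$,
\[
\partial_t\big[\alpha(H)\eta(u|p)\big]+\partial_x\big[\alpha(H)q(u;p)\big]=\tfrac1{12}\alpha'(H)(u-p)^4 .
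\]
A decreasing weight thus creates quartic damping. We show that this damping, together with the hyperviscous dissipation, absorbs every other term, provided that $|u-p|$ is small compared with $H^{3/2}$. By \eqref{sym} it is enough to treat $p=0$.

\begin{lemma}\label{lem:entropy}
There is a universal $\theta\in(0,1]$ with the following property. Let $\Lambda\ge1$, and let $H$ be a height on $[-1/\Lambda,0]\times[-1,1]$ such that $H\ge\Lambda$ and $|u|\le\theta H^{3/2}$, where $u=H_x$. Then
\[
\int_{-1/2}^{1/2}\frac{u^2}{H^3}(0,x)\,dx\le\frac C\Lambda .
\]
\end{lemma}
\begin{proof}
All integrals are over $(-1,1)$. Set
\[
\zeta=1-x^2,\qquad a=\zeta^8H^{-3},\qquad k=\big(\zeta^{-2}+u^2H^{-2}\big)^{1/2}\ge1,
\]
and define
\[
E=\frac12\int au^2,\quad G=\int\frac{au^4}H,\quad D=\int au_{xx}^2,\quad I=\int ak^2u_x^2,\quad J=\int ak^4u^2 .
\]
The factor $\zeta^8$ makes these finite and removes all boundary terms below.

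\medskip\noindent\textbf{Step 1: the derivative of $E$.} We have
\[
a_t=\frac{3a}H\Big(\frac{u^2}2+\nu u_x+u_{xxx}\Big),\qquad a_x=a\Big(\frac{8\zeta'}\zeta-\frac{3u}H\Big).
\]
In $E'=\frac12\int a_tu^2+\int auu_t$, the inviscid terms contribute
\[
\frac34G-\int au^2u_x=\frac34G+\frac13\int a_xu^3=-\frac14G+\frac83\int\frac{a\zeta'}\zeta u^3 .
\]
The fourth-order terms contribute
\[
\frac32\int\frac{au^2}Hu_{xxx}-\int auu_{xxxx}=-D-\int\Big[\frac32\Big(\frac{au^2}H\Big)_x+2a_xu_x+a_{xx}u\Big]u_{xx}.
\]
Since $|a_x|\le Cak$, $|a_{xx}|\le Ca(k^2+|u_x|/H)$ and $|u|/H\le k$, the bracket is at most $Ca(k|u_x|+k^2|u|)$ in absolute value. The second-order terms contribute
\[
\frac32\nu\int\frac{au^2}Hu_x-\nu\int auu_{xx}\le C\big(\sqrt{IJ}+\sqrt{DJ}\big),
\]
because $k\ge1$ and $\nu\le1$. Altogether,
\begin{equation}\label{E1}
E'+\frac14G+D\le C\big(\sqrt{DI}+\sqrt{DJ}+\sqrt{IJ}\big)+C\int a\zeta^{-1}|u|^3 .
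\end{equation}

\medskip\noindent\textbf{Step 2: interpolation.} We write $u^2u_x=(u^3/3)_x$ and integrate by parts:
\[
I=-\int u\,(a\zeta^{-2}u_x)_x-\frac13\int u^3(aH^{-2}u_x)_x\le C\int a\big(k^2|u||u_{xx}|+k^3|u||u_x|\big)\le C\big(\sqrt{DJ}+\sqrt{IJ}\big).
\]
Hence $I\le C(\sqrt{DJ}+J)$. By Young's inequality, the first term on the right of \eqref{E1} is then at most $D+CJ$. The hypothesis $u^2\le\theta^2H^3$ enters only now:
\[
J\le2\int\frac{au^6}{H^4}+2\int a\zeta^{-4}u^2\le2\theta^2G+2\int a\zeta^{-4}u^2 .
\]
The constants so far do not depend on $\theta$. Fixing $\theta$ small, we obtain
\begin{equation}\label{E2}
E'+\frac18G\le C\int a\zeta^{-4}u^2+C\int a\zeta^{-1}|u|^3 .
\end{equation}

\medskip\noindent\textbf{Step 3: a Riccati inequality.} By H\"older's inequality and $H\ge\Lambda\ge1$,
\[
\int a\zeta^{-4}u^2\le G^{1/2}\Big(\int H^{-2}\Big)^{1/2}\le CG^{1/2},\qquad
\int a\zeta^{-1}|u|^3\le G^{3/4}\Big(\int\zeta^4\Big)^{1/4}\le CG^{3/4}.
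\]
So \eqref{E2} gives $E'+G/16\le C$. Also $4E^2\le G\int aH\le2G/\Lambda^2$. The function $Y(s)=\Lambda E(s/\Lambda)$ therefore satisfies $Y'+Y^2/8\le C$ on $[-1,0]$. Comparison with the supersolution $8/(1+s)+\sqrt{8C}$ bounds $Y(0)$ by a universal constant, regardless of $Y(-1)$. This proves the lemma.
\end{proof}

\section{Proof of Proposition \ref{prop:harnack}}\label{sec:harnack}
The hypothesis $|u|\le\theta H^{3/2}$ of Lemma \ref{lem:entropy} is invariant under rescaling, while its conclusion improves as $\Lambda$ grows. This lets us remove the hypothesis. We first record the regularity that it implies.

\subsection{Regularity at the natural scale}
\begin{lemma}\label{lem:critical}
There is a universal $r_0\in(0,\frac12)$ with the following property. Let $0<\ell\le1$, and let $H>0$ be a height on $Q_\ell$ with $|u|\le H^{3/2}$ and $H(0,0)\le\ell^{-2}$. Then for $|x|\le r_0\ell$ and $j\ge0$,
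\[
H(0,x)\le2\ell^{-2},\qquad|\partial_x^ju(0,x)|\le C_j\ell^{-3-j}.
\]
\end{lemma}
\begin{proof}
Rescale so that $\ell=1$. The function $H^{-1/2}$ is $\frac12$-Lipschitz in $x$. So $H(0,x)\le(8/7)^2<2$ for $|x|\le\frac14$. Let $\varphi(x)=4\gamma(4x)$ and $N(t)=\int H(t,x)\varphi(x)\,dx$. Then $N(0)<2$.

At any time at which $N(t)\le4$, we have $H^{-1/2}\ge\frac12$ somewhere in $[-\frac14,\frac14]$. Hence $H^{-1/2}\ge\frac14$ and $|u|\le64$ on all of this interval, and
\[
|N'(t)|=\Big|\int\Big[-\tfrac12u^2\varphi+u(\nu\varphi'+\varphi''')\Big]dx\Big|\le C .
\]
By continuity, $N\le4$ on $[-c,0]$ for a universal $c>0$. So $|u|\le64$ on $[-c,0]\times[-\frac14,\frac14]$, and Lemma \ref{lem:interior} concludes the proof.
\end{proof}

\subsection{Removing the smallness hypothesis}
\begin{lemma}\label{lem:gradient}
There is a universal $K_0\ge1$ such that, for $0<r\le1$, every height $h\ge0$ on $Q_r$ satisfies
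\[
|u(0,0)|\le\theta\big(h(0,0)+K_0r^{-2}\big)^{3/2}.
\]
\end{lemma}
\begin{proof}
Rescale so that $r=1$. On $Q_1$ define
\[
\delta(t,x)=\min\big((1+t)^{1/4},1-|x|\big),\qquad\Psi=(|u|/\theta)^{2/3}-h,\qquad K=\max_{Q_1}\delta^2\Psi .
\]
Since $\delta(0,0)=1$, it suffices to bound $K$ by a universal constant. We may assume $K\ge1$. Let the maximum be attained at $z$, and put $\rho=\delta(z)/2>0$. Then $Q_\rho(z)\subset Q_1$, and $\delta\ge\rho$ on $Q_\rho(z)$.

Translate $z$ to the origin and rescale by $\rho$, which multiplies $\Psi$ by $\rho^2$. Keeping the same letters, we have a height $h\ge0$ on $Q_1$ with
\[
\Psi\le K\ \text{ on }Q_1,\qquad\Psi(0,0)=K/4 .
\]
Set $\Lambda=h(0,0)+K$ and $H=h+\Lambda$. Then $H\ge\Lambda$ and $|u|\le\theta H^{3/2}$ on $Q_1$, while
\[
H(0,0)\le2\Lambda,\qquad|u(0,0)|\ge\theta(\Lambda/4)^{3/2}.
\]
Apply Lemma \ref{lem:critical} with $\ell=(2\Lambda)^{-1/2}$. At time $0$ it gives $H\le4\Lambda$ and $|u_x|\le C\Lambda^2$ for $|x|\le r_0\ell$. Hence $|u(0,x)|\ge c\Lambda^{3/2}$ for $|x|\le c\Lambda^{-1/2}$. Comparing with Lemma \ref{lem:entropy},
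\[
c\Lambda^{-1/2}\le\int_{-1/2}^{1/2}\frac{u^2}{H^3}(0,x)\,dx\le C\Lambda^{-1}.
\]
Therefore $K\le\Lambda\le C$.
\end{proof}

\subsection{Conclusion of the proof}
Let $h$ and $K$ be as in Proposition \ref{prop:harnack}, and put $\Lambda_0=2K_0K$. Apply Lemma \ref{lem:gradient} with $r=(2K)^{-1/4}$ around each point of $[-\frac1{2K},0]\times[-2,2]$. As $K_0r^{-2}\le\Lambda_0$, on that rectangle we have
\begin{equation}\label{small}
|u|\le\theta(h+\Lambda)^{3/2}\qquad\text{for every }\Lambda\ge\Lambda_0 .
\end{equation}
So Lemma \ref{lem:entropy} applies to $h+\Lambda$, centered at $x=\pm\frac12$. It gives
\[
\int_{-1}^1\big|\partial_x(h(0,x)+\Lambda)^{-1/2}\big|^2\,dx\le\frac C\Lambda\qquad\text{for every }\Lambda\ge\Lambda_0 .
\]
Let $x,y\in[-1,1]$ and $\Lambda\ge\Lambda_0$, with $h(0,x)\le\Lambda$. By the Cauchy--Schwarz inequality,
\[
(h(0,y)+\Lambda)^{-1/2}\ge(2\Lambda)^{-1/2}-\big(C|x-y|/\Lambda\big)^{1/2}\ge(4\Lambda)^{-1/2}
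\]
as soon as $|x-y|\le\delta_0$, for a universal $\delta_0>0$. In that case $h(0,y)\le3\Lambda$. Start from a point where $h(0,\cdot)\le K\le\Lambda_0$, and repeat this step at most $\lceil2/\delta_0\rceil$ times, tripling $\Lambda$ each time. We obtain $h(0,\cdot)\le C_*K$ on $[-1,1]$.

Finally, let $|x|\le1$ and $\ell=(C_*K+\Lambda_0)^{-1/2}$. Then $Q_\ell(0,x)$ lies in the rectangle where \eqref{small} holds. Lemma \ref{lem:critical}, applied to $h+\Lambda_0$, gives $|\partial_x^ju(0,x)|\le C_jK^{(3+j)/2}$. \qed

\appendix
\section{Interior regularity and local existence}\label{app}
We use two standard bounds for the semigroup $e^{-t\partial_x^4}$. With $\mathcal C^\alpha=B^\alpha_{\infty,\infty}(\R)$ denoting the H\"older--Zygmund spaces, for $0\le i\le3$,
\begin{equation}\label{kernel}
\norm{\partial_x^ie^{-t\partial_x^4}}_{L^\infty\to L^\infty}\le Ct^{-i/4}\quad(t>0),\qquad
\norm{\partial_x^ie^{-t\partial_x^4}}_{\mathcal C^\alpha\to\mathcal C^{\alpha+1/2}}\le C_\alpha t^{-7/8}\quad(0<t\le1).
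\end{equation}

\begin{lemma}\label{lem:interior}
Let $0\le\nu\le1$ and $0<r\le1$. Suppose that $u$ solves the equation in \eqref{ks} on $[-r,0]\times[-r,r]$, with $|u|\le B$. Then $|\partial_x^ju|\le C(j,B,r)$ on $[-\frac r2,0]\times[-\frac r2,\frac r2]$.
\end{lemma}
\begin{proof}
Let $\chi$ be a smooth cutoff vanishing near the bottom and the sides of the rectangle. By the Leibniz rule,
\[
(\partial_t+\partial_x^4)(\chi u)=\sum_{i=0}^3\partial_x^i\big(\chi_iu+\tilde\chi_iu^2\big),
\]
where $\chi_i,\tilde\chi_i$ are smooth, supported in the support of $\chi$, and bounded with all derivatives uniformly in $\nu$. Recall that $L^\infty\subset\mathcal C^0$, and that $\mathcal C^\alpha$ is an algebra for $\alpha>0$. So Duhamel's formula and \eqref{kernel} gain half a derivative in $x$ on the set where $\chi=1$. Repeat with $2j+1$ nested cutoffs.
\end{proof}

\begin{lemma}\label{lem:local}
Let $0\le\nu\le1$ and $M=\max(\norm{u^0}_{L^\infty},\nu^{3/2})>0$. There is a universal $c\in(0,1]$ such that, with $t_0=cM^{-4/3}$, the equation
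\[
u(t)=e^{-t\partial_x^4}u^0-\int_0^te^{-(t-s)\partial_x^4}\big[\tfrac12(u^2)_x+\nu u_{xx}\big](s)\,ds
\]
has a unique bounded solution on $[0,3t_0]$, and $|u|\le CM$ there. This solution is smooth for $t>0$, and it can be continued for as long as it stays bounded.
\end{lemma}
\begin{proof}
By \eqref{kernel}, the right-hand side defines a contraction on a ball of radius $CM$ in $L^\infty((0,T)\times\R)$ once $MT^{3/4}+\nu T^{1/2}$ is small. This holds for $T=3t_0$ if $c$ is small. Uniqueness and continuation follow by repeating the argument. The proof of Lemma \ref{lem:interior} applies to bounded distributional solutions, and gives smoothness for $t>0$.
\end{proof}

\end{document}
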